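# Collision-free Motions of an Infinite Newtonian Universe: From Fixed Ends to Global Existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Infinitely many equal point masses, placed in space according to a Poisson process or any other homogeneous law of finite energy, can be given velocities for which Newton's equations have a collision-free solution for all future time. This holds in a static universe as well as in an expanding one. The solution minimizes the action per unit volume. The same method joins any two such configurations in a prescribed time, and traces any of them back to the big bang.

## 0. Introduction

Whether stars spread through the whole of space can avoid falling together is a question as old as the correspondence between Bentley and Newton. The equations are now agreed upon. One sums the attractions over balls centered at the attracted body, which amounts to subtracting a uniform background [Ki], [J]. These equations underlie the cosmological $N$-body simulations [BJ], and for a Poisson configuration the force is known to be well defined at the initial instant [CP].

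The existence of motions is another matter. The theory of infinite particle systems [La], [FD], [CMP] requires stable interactions of short range, and gravity is neither stable nor of short range. For the gravitational Vlasov equation, infinite mass has been treated when the density decays at infinity [CM]. The discrete cosmologies of [EG] are finite and homothetic. Peebles [P] proposed to recover the past orbits of galaxies from their present positions by least action, and this problem has been solved for a periodic continuous medium [BF], [Lo]. To my knowledge, the only global solutions previously available for point masses of positive density are comoving equilibria and spatially periodic solutions.

We prove that a global collision-free solution starts from almost every sample of any homogeneous configuration of finite energy (Theorem 2). The main step is the solution of the problem with two fixed ends (Theorem 1). The initial velocities are produced by the construction. The Cauchy problem with prescribed velocities is not solved here.

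Collisions are excluded by Marchal's averaging over a sphere of displacements [M], in the form given by Chenciner [C]. In infinite volume two further difficulties appear: it is not clear that any path has finite action, and a single body has no weight in the action per unit volume. Both are overcome by displacing infinitely many bodies independently at random.

**Notations.** The masses, the gravitational constant and the mean density are equal to 1. With $r_{ij}=|x_i-x_j|$, the equations are

$$\ddot x_i=\kappa(t)F_i,\qquad F_i=\lim_{R\to\infty}\sum_{j\ne i}\chi\Big(\frac{r_{ij}}R\Big)\frac{x_j-x_i}{r_{ij}^3},\qquad x_i\in\mathbb R^3. \tag{N}$$

The cut-off $\chi$ is any smooth nonincreasing function with compact support which equals 1 near 0. The function $\kappa$ is continuous and positive. The static universe corresponds to $\kappa=1$. For a universe with scale factor $a(\tau)$, the $x_i$ are comoving positions, $dt=d\tau/a^2$ and $\kappa=a$.

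A *solution* on an interval is a family of $C^2$ paths with the following properties: no two bodies collide, only finitely many visit a compact set during a compact time interval, and (N) holds with a limit which is locally uniform in $t$.

A *homogeneous configuration* $p=(p_i)$ is a point process in $\mathbb R^3$ of intensity 1 whose law is translation invariant. We write $\mu=\sum\delta_{p_i}$. Whenever further data are attached to the points, their joint law with $p$ is assumed translation invariant. In particular, a *homogeneous motion* $x=(x_i(t))$ attaches a locally $H^1$ path to each point. The mean per body of a quantity $\psi_i$ is

$$\langle\psi\rangle=\mathbb E\sum_{p_i\in[0,1]^3}\psi_i .$$

We use freely the mass transport principle [Ka]. For functions $h_i$ attached to the points it gives $\mathbb E\sum_i h_i(0)=\langle\int h_i\rangle$. It also shows that $\langle\sum_j\psi_{ij}\rangle=\langle\sum_j\psi_{ji}\rangle$, and that displacing the points changes neither the intensity nor $\langle\psi\rangle$.

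## 1. The fixed-ends problem at positive density

**Question.** Given the initial and final positions $p_i,q_i$ of infinitely many bodies filling space homogeneously, is there a solution of (N) which carries each $p_i$ to $q_i$ in a given time?

We first need a substitute for $\sum_{i<j}1/r_{ij}$. Fix a smooth radial probability density $\eta$ supported in the unit ball, and set

$$v=\eta*\eta*\frac1{|\cdot|},\qquad g=\frac1{|\cdot|}-v .$$

By Newton's theorem, $g\ge0$ and $g(z)=0$ for $|z|\ge2$. For a stationary integrable random field $f$, let

$$\|f\|^2=4\pi\int_0^\infty\mathbb E\,|e^{s\Delta/2}f(0)|^2\,ds. \tag{1}$$

If $f$ is square integrable with spectral measure $\sigma_f$, this equals $\int4\pi|k|^{-2}d\sigma_f$. The *energy* of a homogeneous configuration is

$$\mathcal E(p)=\frac12\|\eta*\mu-1\|^2+\frac12\Big\langle\sum_{j\ne i}g(p_i-p_j)\Big\rangle\in[0,\infty].$$

Up to a constant, this is the jellium energy per particle, written with smeared charges as in [LN], [RS]. It is the opposite of the gravitational energy.

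For the Poisson process, $2\mathcal E=v(0)+\int g$. More generally, the energy is finite if the pair correlation is $O(r^{-\gamma})$ at small distances with $\gamma<2$, and the power spectrum is $O(|k|^n)$ near $k=0$ with $n>-1$. No mixing assumption is made.

The *action* of a homogeneous motion is

$$\mathcal A(x)=\int_0^T\Big(\frac12\langle|\dot x(t)|^2\rangle+\kappa(t)\,\mathcal E(x(t))\Big)dt .$$

**Theorem 1.** *Let $T<\infty$ and let $\kappa$ be continuous, positive and integrable on $]0,T[$. Let $(p_i,q_i)$ be a homogeneous family of pairs such that $\mathcal E(p)$, $\mathcal E(q)$ and $\langle|q-p|^2\rangle$ are finite. Then $\mathcal A$ attains a finite minimum among homogeneous motions whose ends have the law of $(p_i,q_i)$. Every minimizer is almost surely a solution of (N) on $]0,T[$.*

Conditioning on the ends, we see that the Question has a positive answer for almost every sample. We show in 4.1 that any two configurations of finite energy can be paired in the required way.

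The next section treats collisions for a single body. Section 3 constructs a minimizer and shows that this one-body argument applies to each of its bodies.

## 2. One body among moving masses as a model for the exclusion of collisions

Nothing is random in this section. Let $J$ be a compact interval on which $\kappa$ is continuous and positive. Let $y_j\in H^1(J,\mathbb R^3)$ be paths of which only finitely many meet any compact set. Consider a potential

$$U(t,z)=V(t,z)+\sum_jg(z-y_j(t)),\qquad \Delta_zU=4\pi\Big(1-\sum_j\delta_{y_j(t)}\Big),$$

where $V$ is continuous. Let $x\in H^1(J,\mathbb R^3)$ satisfy $\int_JU(t,x(t))\,dt<\infty$. For $\xi\in H^1_0(J,\mathbb R^3)$, set

$$\delta A(\xi)=\int_J\Big(\dot x\cdot\dot\xi+\frac12|\dot\xi|^2+\kappa\,\big[U(t,x+\xi)-U(t,x)\big]\Big)dt\in\;]-\infty,+\infty].$$

Let $\mathcal R$ be the countable set of nonnegative piecewise affine functions with rational vertices and support in the interior of $J$.

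**Proposition 1.** *Suppose that, for every $R\in\mathcal R$, we have $\delta A(R\sigma)\ge0$ for almost every $\sigma\in S^2$. Then, with $r_j=|x-y_j|$,*

$$\int_J\kappa\sum_j\Big(\frac1{r_j}-\frac1R\Big)_+dt\;\le\;\int_J\Big(\frac12\dot R^2+\frac{2\pi}3\kappa R^2\Big)dt\qquad(R\in\mathcal R), \tag{2}$$

*and no $r_j$ vanishes in the interior of $J$.*

**Proof.** By the equation for $U$ and Newton's theorem, the mean of $U(t,\cdot)$ over the sphere of center $x(t)$ and radius $R(t)$ is, for almost every $t$,

$$U(t,x(t))+\frac{2\pi}3R^2-\sum_j\Big(\frac1{r_j}-\frac1R\Big)_+ .$$

The term $\dot R\,\dot x\cdot\sigma$ has mean zero. The integrand of $\delta A(R\sigma)$ is bounded below by an integrable function, so we may average over $\sigma$ under the integral. This gives (2).

Suppose that $r_j(t_0)=0$ at an interior time. Since $x-y_j\in H^1$, we have $r_j(t)\le C|t-t_0|^{1/2}$. Take $R=\rho\varphi$, where $\varphi\in\mathcal R$ equals 1 near $t_0$ and $\rho$ is small and rational. For $|t-t_0|\le(\rho/2C)^2$ we have $1/r_j-1/R\ge1/\rho$. All the other terms on the left of (2) are nonnegative, so the left side is at least $c\rho$ with $c>0$. The right side is $O(\rho^2)$, a contradiction. ∎

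**Remark.** The collision need not be isolated, and the $y_j$ need not satisfy any equation.

## 3. Proof of Theorem 1

**3.1 Properties of the energy.** We write $(\cdot,\cdot)$ for the scalar product associated with (1).

(i) If $Z$ is a stationary square integrable vector field, the spectral theorem gives $\|\operatorname{div}Z\|^2\le4\pi\,\mathbb E|Z(0)|^2$.

(ii) If $f$ is square integrable and $\|f\|<\infty$, the multiplier $4\pi ik/|k|^2$ defines a stationary field $G$ of zero spatial mean such that

$$\operatorname{curl}G=0,\qquad\operatorname{div}G=-4\pi f,\qquad\mathbb E|G(0)|^2=4\pi\|f\|^2,\qquad(f,\operatorname{div}Z)=-\mathbb E[G(0)\cdot Z(0)].$$

The first two equations determine $G$ among stationary integrable fields of zero spatial mean. Indeed, the difference of two such fields is harmonic. It therefore equals its averages over large balls, and these tend to 0.

(iii) Let $u_i$ be functions attached to the points, with $\langle\int|u_i|\rangle$ and $\langle\int u_i^2\rangle$ finite. Suppose that, conditionally on data which determine the points and $f$, the $u_i$ are independent and centered. Computing the conditional variance in (1) gives

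$$\Big\|f+\sum u_i\Big\|^2=\|f\|^2+\langle D(u_i)\rangle,\qquad D(u)=\iint\frac{u(y)u(z)}{|y-z|}\,dy\,dz .$$

(iv) We have $1/|z|\le g(z)+v(0)$, so $g$ is bounded below by a positive constant near 0. Hence, for bounded $K$,

$$\mathbb E\,\mu(K)^2\le C_K(1+\mathcal E(p)),\qquad\Big\langle\sum_{j\ne i,\ |p_i-p_j|\le6}\frac1{|p_i-p_j|}\Big\rangle\le C(1+\mathcal E(p)). \tag{3}$$

(v) Every sequence of homogeneous configurations of bounded energy has a subsequence which converges in law. By (3) the counts are uniformly integrable, so the limit has intensity 1. The energy is lower semicontinuous for this convergence. For its second term, this holds because $g$ is nonnegative and lower semicontinuous. For the first, the variables $e^{s\Delta/2}(\eta*\mu-1)(0)$ converge in law, because distant points contribute uniformly little in $L^1$. Fatou's lemma then applies to (1).

**3.2 A motion of finite action.** Straight segments from $p_i$ to $q_i$ may focus many bodies into a small region. We spread each body over a ball whose radius is at least its displacement.

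**Proposition 2.** *Let $p$ be a homogeneous configuration, with vectors $d_i$ and radii $r_i\ge|d_i|$ attached to its points. Let the $\sigma_i$ be uniform in the unit ball, independent of each other and of these data. Then $y_i=p_i+d_i+r_i\sigma_i$ satisfies*

$$\mathcal E(y)\le C\big(1+\mathcal E(p)+\langle r^2\rangle\big),$$

*where $C$ depends only on $\eta$.*

**Proof.** We may assume that the right side is finite. Put $f=\eta*\mu-1$.

*Spreading.* Given radii $s_i$, let $\beta_i^s$ be the uniform probability on $B(p_i,s_i)$, and let $h_i^s=(\delta_{p_i}-\beta_i^s)*|\cdot|^{-1}$. The function $h_i^s$ is nonnegative, is supported in that ball, and has integral $2\pi s_i^2/5$. Put

$$H^s=\eta*\sum h_i^s,\qquad n^s=\eta*\sum\beta_i^s,\qquad f^s=n^s-1=f+\frac1{4\pi}\Delta H^s .$$

If the radii are bounded, these fields and their derivatives are square integrable by (3). Then (ii) and an integration by parts give

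$$\|f^s\|^2-\|f\|^2=\frac1{4\pi}(f^s+f,\Delta H^s)=-\mathbb E\big[H^s\,(n^s+\eta*\mu-2)\big],$$

the fields being evaluated at 0. Therefore

$$\|f^s\|^2+\mathbb E[H^sn^s]\le\|f\|^2+\frac{4\pi}5\langle s^2\rangle. \tag{4}$$

If we only know that $\langle s^2\rangle<\infty$, we apply (4) to $\min(s_i,m)$. As $m\to\infty$ the fields converge in $L^1$, and (4) persists by Fatou's lemma.

*Translating.* Let $b_i=\beta_i^r(\cdot-d_i)$ be the conditional law of $y_i$. Put $\nu=\sum b_i$ and $\bar f=\eta*\nu-1$. We have

$$b_i-\beta_i^r=\operatorname{div}Z_i,\qquad Z_i=-d_i\int_0^1\beta_i^r(\cdot-\lambda d_i)\,d\lambda,$$

with $Z_i=0$ if $r_i=0$. The field $Z_i$ is supported in $B(p_i,2r_i)$ and bounded by $Cr_i^{-2}$. On that ball, $h_i^{4r}\ge5/(32r_i)$ and $\beta_i^{4r}=cr_i^{-3}$. Thus $|Z_i|\le C(h_i^{4r}\beta_i^{4r})^{1/2}$, and the Cauchy–Schwarz inequality gives

$$\Big|\eta*\sum Z_i\Big|^2\le C\,H^{4r}n^{4r}.$$

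Now $\bar f=f^r+\operatorname{div}(\eta*\sum Z_i)$. Using (i), and (4) with $s=r$ and $s=4r$, we obtain

$$\|\bar f\|^2\le C\big(\|f\|^2+\langle r^2\rangle\big). \tag{5}$$

*Sampling.* Apply (iii) to $u_i=\eta(\cdot-y_i)-\eta*b_i$. The conditional mean of $D(u_i)$ is at most $D(\eta)=v(0)$. Hence the first term of $\mathcal E(y)$ is at most $\frac12(\|\bar f\|^2+v(0))$.

The second term is $\frac12\langle\sum_{j\ne i}\int g*b_i\,db_j\rangle$. We split the pairs into two classes.

If both radii are less than 1, the pair contributes only when $\ell=|p_i-p_j|\le6$, and it contributes at most $12/\ell$. Indeed, either both radii are at most $\ell/8$, and then $|y_i-y_j|\ge\ell/2$, or the larger radius $r$ exceeds $\ell/8$, and then the potential of its ball is at most $3/(2r)\le12/\ell$. These pairs are controlled by (3).

If one radius, say $r_i$, is at least 1, then $g*b_i(z)\le C\,b_i(B(z,3))$ for all $z$. These pairs contribute at most $C\,\mathbb E\,\nu(B(0,5))^2$. The integrand of (1) is nonincreasing in $s$ and the heat kernel is positive, so this is at most $C(1+\|\bar f\|^2)$. We conclude by (5). ∎

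Now put $\lambda=t/T$ and

$$x_i(t)=(1-\lambda)p_i+\lambda q_i+\min(\lambda,1-\lambda)\,|q_i-p_i|\,\sigma_i. \tag{6}$$

Apply Proposition 2 to $p$ for $\lambda\le1/2$, and to $q$ for $\lambda\ge1/2$. It shows that $\mathcal E(x(t))$ is bounded. Since $|\dot x_i|\le2|q_i-p_i|/T$, the motion (6) has finite action.

**3.3 Existence of a minimizer.** Regard a motion as the point process $(x_i(0))$ marked by the continuous paths $x_i-x_i(0)$, with the topology of locally uniform convergence.

Along a minimizing sequence, the law of $x(0)$ is fixed and $\langle\int|\dot x|^2\rangle$ is bounded. By Ascoli's theorem the laws of the typical mark are tight. A subsequence therefore converges in law as a marked point process [Ka], and the laws of the typical mark converge as well. The limit is homogeneous and its ends have the prescribed law. The kinetic term is lower semicontinuous, being the mean of a nonnegative lower semicontinuous function of the mark.

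The mean number of bodies which lie in a bounded set $K$ at time $t$ and have moved by more than $L$ is at most $C|K|t/L^2$. Hence $x(t)$ converges in law for each $t$. By (v) and Fatou's lemma, the limit is a minimizer.

From now on, $x$ is any minimizer and $J\subset\,]0,T[$ is a compact interval. Thus $\int_J(\langle|\dot x|^2\rangle+\mathcal E(x))\,dt<\infty$. The mean number of bodies which visit a ball $K$ during $J$ is at most $C_K\langle1+\int_J|\dot x|\rangle$, so this number is almost surely finite.

**3.4 The potential felt by one body.** We first choose the field of (ii) continuously in time. Let $f_t=\eta*\mu_t-1$ and $j_t=\sum\dot x_i\,\eta(\cdot-x_i)$, so that $\partial_tf=-\operatorname{div}j$. The inequalities of Cauchy–Schwarz and Hölder give

$$\mathbb E|j_t(0)|^{4/3}\le\big(\mathbb E\,(\eta*\mu_t)(0)^2\big)^{1/3}\langle|\dot x|^2\rangle^{2/3},$$

which is integrable on $J$ by (3).

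Let $\Pi$ be the projection of stationary vector fields with symbol $k\otimes k/|k|^2$, taken to be 0 at $k=0$. By transference of the Calderón–Zygmund inequality [CW], $\Pi$ is bounded on $L^m$ of the probability space for $1<m<\infty$. Choose $t_0\in J$ with $\mathcal E(x(t_0))<\infty$, let $G_{t_0}$ be the field given by (ii), and set

$$G_t=G_{t_0}+4\pi\int_{t_0}^t\Pi j_s\,ds .$$

This field is curl-free, has zero spatial mean and has divergence $-4\pi f_t$. It is therefore the field of (ii) whenever $\mathcal E(x(t))<\infty$. Moreover, $\eta*G_t(z)$ is almost surely continuous in $(t,z)$, and

$$\mathbb E\sup_{t\in J}|\eta*G_t(0)|<\infty. \tag{7}$$

Let $\Psi_t$ be the primitive of $\eta*G_t$ which vanishes at 0. Define

$$W_t=\Psi_t+\sum_jg(\cdot-x_j),\qquad U_i(t,z)=\Psi_t(z)-v(z-x_i)+\sum_{j\ne i}g(z-x_j).$$

Then $\Delta W_t=4\pi(1-\mu_t)$ and $U_i=W_t-|\cdot-x_i|^{-1}$. So $U_i$ is a potential of the kind considered in Section 2, created by the bodies other than $i$. It is almost surely integrable along $x_i$. We write $\delta A_i$ for the corresponding variation.

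**3.5 Each body minimizes its own action.**

**Proposition 3.** *For each fixed $\xi\in H^1_0(J,\mathbb R^3)$, almost surely $\delta A_i(\xi)\ge0$ for all $i$.*

**Proof.** Otherwise the bodies with $\delta A_i(\xi)<0$ have positive intensity. Call two bodies neighbours if they come within distance $2+2\max|\xi|$ of each other during $J$. Each body has finitely many neighbours. Give the bodies independent uniform labels, and let $S$ be the set of bodies with $\delta A_i(\xi)<0$ whose label is smaller than those of all their neighbours. Then $S$ has positive intensity and contains no two neighbours.

Independently and with probability $\varepsilon$, replace each path $x_i$, $i\in S$, by $x_i+\xi$. The new motion $x^\varepsilon$ is homogeneous and has the same ends. The kinetic term changes by $\varepsilon\langle1_S(\dot x_i\cdot\dot\xi+\frac12|\dot\xi|^2)\rangle$. Members of $S$ do not interact through $g$, so the second term of the energy changes by

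$$\varepsilon\Big\langle1_S\sum_{j\ne i}\big[g(x_i+\xi-x_j)-g(x_i-x_j)\big]\Big\rangle .$$

For the first term of the energy, write

$$u_i=\eta(\cdot-x_i-\xi)-\eta(\cdot-x_i)=\operatorname{div}Z_i,\qquad Z_i=-\xi\int_0^1\eta(\cdot-x_i-\lambda\xi)\,d\lambda .$$

The field $Z=\sum_SZ_i$ is bounded, since its terms have disjoint supports. By (iii), the change is

$$\varepsilon(f_t,\operatorname{div}Z)+\frac{\varepsilon^2}2\|\operatorname{div}Z\|^2+\frac{\varepsilon(1-\varepsilon)}2\langle1_SD(u_i)\rangle .$$

By (ii), $(f_t,\operatorname{div}Z)=\langle1_S[\Psi_t(x_i+\xi)-\Psi_t(x_i)]\rangle$. Also $\frac12D(u_i)=v(0)-v(\xi)$. The terms of order $\varepsilon$ thus reproduce the increment of $U_i$, and

$$\mathcal A(x^\varepsilon)-\mathcal A(x)=\varepsilon\langle1_S\,\delta A_i(\xi)\rangle+O(\varepsilon^2).$$

All these terms are integrable. For the displaced $g$-terms this follows from $\delta A_i(\xi)<0$ on $S$, and for the others from the finiteness of the action. The right side is negative for small $\varepsilon$, which contradicts minimality. ∎

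**3.6 Newton's equations.** By Proposition 3 and Fubini's theorem, almost surely every body satisfies the hypothesis of Proposition 1. Exhausting $]0,T[$ by countably many intervals $J$, we find that there is no collision.

Consequently $\nabla U_i$ is continuous near the graph of $x_i$. Apply Proposition 3 to the countably many variations $\pm Re$, where $R\in\mathcal R$ and $e$ is a coordinate vector, and let their amplitude tend to 0. This gives

$$\ddot x_i=\kappa\nabla U_i(t,x_i)$$

in the weak sense. The right side is continuous, so $x_i$ is $C^2$.

It remains to identify the force. Let $\theta(z)=-\chi'(|z|)/(4\pi|z|^2)$, which is a probability density. For a constant $R>0$, set

$$\theta_R=R^{-3}\theta(\cdot/R),\qquad k_R=(\delta_0-\theta_R)*|\cdot|^{-1}.$$

The kernel $k_R$ has compact support, and $\nabla k_R(z)=-\chi(|z|/R)\,z/|z|^3$. Convolving $\Delta W_t=4\pi(1-\mu_t)$ with $k_R$ gives $W_t=\theta_R*W_t+k_R*(\mu_t-1)$. Subtract $|\cdot-x_i|^{-1}$ and differentiate at $x_i$:

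$$\nabla U_i(t,x_i)=\sum_{j\ne i}\chi\Big(\frac{r_{ij}}R\Big)\frac{x_j-x_i}{r_{ij}^3}+(\nabla\theta_R*g*\mu_t)(x_i)+(\theta_R*\eta*G_t)(x_i).$$

By the ergodic theorem, $O(R^3)$ bodies visit $B(0,R)$ during $J$. The second term is therefore $O(1/R)$, uniformly on $J$.

For the third term, (7) allows us to apply the ergodic theorem to the field $z\mapsto(\eta*G_t(z))_{t\in J}$, with values in $C(J,\mathbb R^3)$. Its spatial mean is zero, so $\theta_R*\eta*G_t(0)\to0$ uniformly on $J$. Replacing 0 by a point of a fixed compact set changes this quantity by $O(1/R)$.

Thus $\nabla U_i(t,x_i)=F_i$, with locally uniform convergence. Theorem 1 is proved. ∎

## 4. Global solutions

**4.1 Pairing two configurations.**

**Proposition 4.** *Any two homogeneous configurations of finite energy can be realized as the two projections of a homogeneous family of pairs $(p_i,q_i)$ with $\langle|q-p|^2\rangle<\infty$.*

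**Proof.** We first transport Lebesgue measure to $p$ by the flow of Dacorogna and Moser [DM]. See [HL] for this link between Coulomb energy and transport in the plane. With $G$ as in (ii) and $0<s\le1$, set

$$\rho_s=s^2+(1-s^2)\,\eta*\mu,\qquad w_s=-\frac{sG}{2\pi\rho_s}.$$

These fields are smooth. They satisfy $\partial_s\rho_s+\operatorname{div}(\rho_sw_s)=0$ and $\rho_s|w_s|^2\le|G|^2/4\pi^2$.

Run the flow of $w$ backwards from $s=1$, starting with Lebesgue measure. The trajectories still defined at time $s$ have density at most $\rho_s$. By mass transport, the mean of $\int|\gamma'(s)|^2ds$ over the lifetime of a trajectory $\gamma$ is at most $\mathbb E|G(0)|^2/4\pi^2$. Almost every trajectory therefore has finite length and extends to $s=0$. The image measure at time $s$ has intensity 1, so it equals $\rho_s$. Letting $s\to0$, we find that the final image is $\eta*\mu$.

Share the mass arriving at a point $y$ among the bodies in proportion to $\eta(y-p_i)$. This gives functions $a_i\ge0$ of the starting point such that

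$$\sum_ia_i=1,\qquad\int a_i=1,\qquad\Big\langle\int a_i(z)\,|z-p_i|^2dz\Big\rangle<\infty .$$

Take $q$ independent of $p$, with corresponding functions $a'_j$. The matrix $\pi_{ij}=\int a_ia'_j$ is doubly stochastic, and $\langle\sum_j\pi_{ij}|p_i-q_j|^2\rangle<\infty$.

Cut space into cubes of side $L$ by a uniformly shifted grid. In each cube, the restriction of $\pi$ is a finite doubly substochastic matrix. By the Birkhoff–von Neumann theorem it is the mean of a random partial matching. Choose these matchings independently in different cubes.

As $L\to\infty$, the intensity of unmatched points tends to 0, while the mean square length of the pairs stays bounded. Along a subsequence, $p$, $q$ and the matching converge jointly in law. The limiting matching has intensity 1, so it covers all the points of both configurations. ∎

**4.2 One fixed end.** By (v), the energy attains its minimum $\mathcal E_0$ over homogeneous configurations.

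**Theorem 2.** *Let $0<T\le\infty$. Let $\kappa$ be continuous and positive on $]0,T[$ and integrable near $0$. For every homogeneous configuration $p$ of finite energy, there is a homogeneous motion on $[0,T[$ starting at $p$ which is almost surely a solution of (N) on $]0,T[$ and satisfies*

$$\int_0^T\Big(\frac12\langle|\dot x|^2\rangle+\kappa\,\big(\mathcal E(x)-\mathcal E_0\big)\Big)dt<\infty. \tag{8}$$

*If $\kappa$ is also continuous and positive at $0$, the motion is a solution on $[0,T[$.*

**Proof.** We minimize (8) among homogeneous motions for which $x(0)$ has the law of $p$.

The infimum is finite. Indeed, by Proposition 4 we can pair $p$ with a configuration of energy $\mathcal E_0$. We join the two by (6) on an interval $[0,T_1]$ with $T_1<T$, and leave the bodies at rest afterwards.

The integrand of (8) is nonnegative, so the argument of 3.3 gives a minimizer. Sections 3.4 to 3.6 only use finiteness of the action on compact subintervals, and minimality under variations supported in them. They apply without change.

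Finally, suppose that $\kappa$ is continuous and positive at 0. Then the construction of 3.4 and the identification of the force are valid on $J=[0,T_1]$. The $p_i$ are distinct because $\mathcal E(p)<\infty$. Hence the forces are continuous up to $t=0$, and the paths are $C^2$ there. ∎

**4.3 Three applications.**

**(i) The static universe.** Take $\kappa=1$ and $T=\infty$. *For almost every Poisson configuration of stars, there are initial velocities for which (N) has a collision-free solution for all $t\ge0$.* Theorem 2 makes no assumption on $\kappa$ near $T$. The same statement therefore holds for any scale factor, throughout the remaining life of the universe.

**(ii) Peebles' problem.** Suppose that $a(\tau)\sim c\,\tau^{2/3}$ at the big bang, and let $\tau_0$ be the present time. Use the reversed time $t=\int_\tau^{\tau_0}a^{-2}$, which sends the big bang to $T=\infty$.

By Theorem 2, *every homogeneous present configuration of finite energy has a collision-free past which reaches back to the big bang.* By (8), the momenta $a^2\,dx_i/d\tau$ are square integrable on the half-line $t>0$. This is the finite-action form of the condition in [P] that they vanish initially.

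If the scale factor grows exponentially, we may also take $\tau_0=\infty$, because $\int\kappa\,dt=\int d\tau/a$ converges. We then obtain a solution on all of $0<\tau<\infty$ whose comoving configuration tends to any prescribed homogeneous configuration of finite energy.

**(iii) A hot gas which does not cluster.** Let $\kappa=1$, let $p$ be Poisson, and let $q_i=p_i+Tc_i$, with independent Maxwellian vectors $c_i$. The free motion $p_i+tc_i$ is Poisson at each time. Comparing it with the minimizer of Theorem 1 gives

$$\frac1T\int_0^T\langle|\dot x-c|^2\rangle\,dt\le v(0)+\int g .$$

For the uniform density on a ball of radius $b$, the right side is $6/(5b)+4\pi b^2/5$. It is less than 3 when the ball has volume 1, as in [LN], and so it is less than 3 for a suitable smooth $\eta$. This bound depends neither on $T$ nor on the temperature.

By Fatou's lemma, (2) extends to all nonnegative functions in $H^1_0(0,T)$. For $T>2$, apply it to the trapezoid of height $R$ with ramps of duration 1:

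$$\frac1T\int_1^{T-1}\Big\langle\sum_{j\ne i}\Big(\frac1{r_{ij}}-\frac1R\Big)_+\Big\rangle dt\le\Big(\frac{2\pi}3+\frac1T\Big)R^2\qquad\text{for all }R>0 .$$

For a Poisson process the bracket equals $2\pi R^2/3$. In this averaged sense the gas is, at every scale, no more clustered than an ideal gas, up to a relative error $O(1/T)$. This holds over arbitrarily many Jeans times.

## 5. Related results and open problems

For finitely many bodies, Theorem 1 corresponds to the theorem of [M], [C]. The analogue of Theorem 2 is the existence of parabolic motions from any initial configuration [MV], with a minimal central configuration in the role of our configuration of energy $\mathcal E_0$. Other versions of Marchal's lemma are proved in [CY], for a body attracted by collision-free primaries, and in [AM], uniformly for regularized potentials.

The Cauchy problem for Poisson positions and independent Maxwellian velocities remains open, even for a short time. Such data contain nearly isolated clusters with any number of bodies. One therefore meets the unsolved question of whether non-collision singularities of the $n$-body problem have measure zero (see [Q]).

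We have not proved that our solutions are determined by their initial positions and velocities. Nor do we know whether the solutions of 4.3 (iii) have a counterpart which is stationary in time, is not spatially periodic, and has a nearly Maxwellian velocity distribution in each sample.
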